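\documentclass[11pt]{amsart}
\usepackage[a4paper, lmargin=1in, rmargin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[On the average least square-free number]{On the average least square-free number\\ in an arithmetic progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n(q,a)$ be the least square-free number congruent to $a$ modulo $q$. We find an asymptotic formula for the moments of $n(q,a)$ over the reduced classes $a$, for every order $\gamma<5/2$ and with no condition on $q$. This range includes the mean and the variance. For almost all $q$ we extend it to $\gamma<7$. The main step is a bound for the number of classes in which $n(q,a)$ is large. Its proof divides the terms of a progression by auxiliary primes, so that each exceptional class produces many others.
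\end{abstract}

\maketitle

\section{Introduction and statement of results}

For an integer $q\geq 1$, let $R_q$ denote the set of integers $1\leq a\leq q$ with $(a,q)=1$. For $a\in R_q$, let $n(q,a)$ be the first square-free term of the progression
\[
a,\quad a+q,\quad a+2q,\quad \dots
\]
It is conjectured that for every $\varepsilon>0$ we have
\begin{equation}\label{eq:conj}
n(q,a)\ll_\varepsilon q^{1+\varepsilon}.
\end{equation}

Prachar \cite{Pra} proved \eqref{eq:conj} with the exponent $3/2$ in place of $1$, and his estimate was refined by Erd\H{o}s \cite{Erd60} and Hooley \cite{Hoo75}. Heath-Brown \cite{HB82} lowered the exponent to $13/9$, and Nunes \cite{Nun} lowered it to $36/25$ for square-free $q$.

Here we study $n(q,a)$ on average over $a$, a question that goes back to Warlimont \cite{War}. One expects every moment of $n(q,a)/q$ to be determined by local densities, which we now define. For a finite set $S$ of integers, let $\nu_p(S)$ be the number of classes modulo $p^2$ that meet $S$. For an integer $j\geq 0$ and a real $\gamma\geq 0$, put
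\begin{align*}
\rho_q(j)&=\sum_{S\subseteq\{0,\dots,j-1\}}(-1)^{|S|}\prod_{p\nmid q}\Big(1-\frac{\nu_p(S)}{p^2}\Big),\\
C_q(\gamma)&=\sum_{j\geq 0}\big(\rho_q(j)-\rho_q(j+1)\big)\int_j^{j+1}x^\gamma\,\mathrm{d}x .
\end{align*}
We will see that $C_q(\gamma)$ lies between two positive constants depending only on $\gamma$.

\begin{theorem}\label{thm:all}
Fix $0\leq\gamma<5/2$. As $q$ tends to infinity through all integers,
\begin{equation}\label{eq:moment}
\frac{1}{\varphi(q)}\sum_{a\in R_q}\Big(\frac{n(q,a)}{q}\Big)^{\gamma}=C_q(\gamma)+o(1).
\end{equation}
\end{theorem}

To compare this range with earlier work, keep just one term on the left of \eqref{eq:moment}. This gives $n(q,a)\ll q^{1+1/\gamma}$. The exponents of Prachar, Heath-Brown and Nunes correspond in this way to $\gamma=2$, $9/4$ and $25/11$, and Theorem \ref{thm:all} gives an asymptotic formula beyond all three values.

The range is much longer if a few moduli are discarded.

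\begin{theorem}\label{thm:almost}
Fix $0\leq\gamma<7$. There are $\delta>0$ and a set of positive integers, omitting $O(Q^{1-\delta})$ of the integers up to $Q$, such that \eqref{eq:moment} holds as $q$ tends to infinity in this set.
\end{theorem}

We do not prove \eqref{eq:moment} for all $\gamma$. That statement is equivalent to \eqref{eq:conj}, see Remark \ref{rem:equiv}.

\begin{remark}
The mean value is $C_q(1)=\frac12+\sum_{j\geq1}\rho_q(j)$. As $q$ tends to infinity through primes, the limits of $\rho_q(1),\dots,\rho_q(4)$ are approximately
\[
0.3921,\qquad 0.1068,\qquad 0.0186,\qquad 0.0021,
\]
and the average of $n(q,a)$ is about $1.02\,q$.
\end{remark}

The constant $C_q(\gamma)$ comes from the classes in which $n(q,a)/q$ is bounded, and these are easy to count. The difficulty is to control the remaining classes. For an integer $\lambda\geq0$, let
\[
E_q(\lambda)=\{a\in R_q: n(q,a)>\lambda q\}.
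\]
Thus $a\in E_q(\lambda)$ exactly when none of the numbers $a+tq$ with $0\leq t<\lambda$ is square-free.

\begin{theorem}\label{thm:tail}
For every $\varepsilon>0$ and all $q,\lambda\geq1$, we have
\[
|E_q(\lambda)|\ll_\varepsilon \varphi(q)\lambda^{-5/2+\varepsilon}.
\]
\end{theorem}

\begin{theorem}\label{thm:tailalmost}
For every $\varepsilon>0$ there are $\delta>0$ and a set $\mathcal{Q}_\varepsilon$ of positive integers, omitting $O_\varepsilon(Q^{1-\delta})$ of the integers up to $Q$, such that for all $q\in\mathcal{Q}_\varepsilon$ and $\lambda\geq1$,
\[
|E_q(\lambda)|\ll_\varepsilon \varphi(q)\lambda^{-7+\varepsilon}.
\]
\end{theorem}

There is no upper limit on $\lambda$ in either theorem. Taking $\lambda$ so large that the bounds fall below $1$, we obtain the following.

\begin{corollary}
Let $\varepsilon>0$. Then $\max_{a\in R_q}n(q,a)$ is $O_\varepsilon(q^{7/5+\varepsilon})$ for all $q$, and is $O_\varepsilon(q^{8/7+\varepsilon})$ for a set of $q$ of density one.
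\end{corollary}

Section \ref{sec:motivation} gives the background and explains the method. In Section \ref{sec:main} we deduce Theorems \ref{thm:all} and \ref{thm:almost} from the two tail estimates. Section \ref{sec:aux} contains the sieve lemmas used in that deduction, together with a bound for small $\lambda$. Theorems \ref{thm:tail} and \ref{thm:tailalmost} are proved in Section \ref{sec:tail}.

\section{Motivation}\label{sec:motivation}

Let $s_1<s_2<\cdots$ be the square-free numbers. Erd\H{o}s \cite{Erd51} showed that
\begin{equation}\label{eq:gaps}
\sum_{s_{i+1}\leq x}(s_{i+1}-s_i)^{\kappa}\sim B(\kappa)x
\end{equation}
for $0\leq\kappa\leq2$, where $B(\kappa)$ is built from the densities of Mirsky \cite{Mir}. His scheme was to count bounded values by congruence conditions and to show separately that large values are rare. He used it again for the average least quadratic non-residue \cite{Erd61}, and we follow it in Section \ref{sec:main}.

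The range in \eqref{eq:gaps} was extended to $\kappa\leq3$ by Hooley \cite{Hoo73}. Later steps include $\kappa<43/13$ by Filaseta and Trifonov \cite{FT}, $\kappa<11/3$ by Huxley \cite{Hux} and $\kappa<15/4$ by Chan \cite{Cha}. Our problem concerns the waiting time from a given starting point, so our $\gamma$ plays the part of $\kappa-1$. Theorem \ref{thm:all} is therefore the analogue of the range $\kappa<7/2$. The work beyond $\kappa=3$ uses bounds for integer points close to the real curve $x/u^2$, and these do not apply to a progression whose modulus is much larger than its number of terms.

The numbers $\rho_q(j)$ have the following meaning. For each prime $p\nmid q$ choose a class $x_p$ modulo $p^2$, uniformly and independently, and say that $p$ \emph{covers} $t$ if $t\equiv x_p\pmod{p^2}$. By inclusion and exclusion,
\begin{equation}\label{eq:model}
\rho_q(j)=\mathbb{P}(\text{each of }0,\dots,j-1\text{ is covered by some prime}).
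\end{equation}
In particular $\rho_q(j)$ is non-increasing in $j$. Small primes cannot cover a long run. Indeed $\sum_pp^{-2}<0.46$, so there is an absolute constant $\lambda_0$ such that
\begin{equation}\label{eq:small}
\sum_{p\leq\lambda}\Big(\frac{\lambda}{p^2}+1\Big)\leq\frac{\lambda}{2}\qquad(\lambda\geq\lambda_0).
\end{equation}
Hence if $a\in E_q(\lambda)$ and $\lambda\geq\lambda_0$, at least half of the first $\lambda$ terms of the progression have the form $wp^2$ with $p>\lambda$.

One way to bound $|E_q(\lambda)|$ is through the variance of square-free numbers in progressions. Summed over the classes, this variance has size about $q\lambda^{1/2}$ in the relevant range, see \cite{LeB} and \cite{GMRR}. Chebyshev's inequality then saves only $\lambda^{3/2}$. As in the work of Hooley and Huxley on \eqref{eq:gaps}, it is better to count pairs and triples of terms $wp^2$ in a common class. We organise the count of triples by the rank of a set of lattice points, an idea taken from Huxley \cite{Hux}. These counts suffice for $\lambda\leq q^{2/7}$, but not when $\lambda$ and $p$ are both large.

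In that case we use the fact that if $k$ is prime, $k\nmid m$, and $km$ is not square-free, then $m$ is not square-free. Take $k$ slightly smaller than $\lambda$, keep the terms of the progression that are divisible by $k$, and divide them by $k$. We obtain a short run of numbers $up^2$ in the class $a\overline{k}$, where $\overline{k}$ is the inverse of $k$ modulo $q$. The primes $p$ have not changed, but the numbers are now barely larger than $q$, so the cofactors $u$ are small. Two cofactors from the same run almost determine its class, so there are few such classes. On the other hand, each $a\in E_q(\lambda)$ produces nearly $\lambda$ of them as $k$ varies.

\section{Proof of main results}\label{sec:main}

We need two lemmas, whose proofs are postponed to Section \ref{sec:aux}.

\begin{lemma}\label{lem:equi}
Fix $j\geq0$. As $q\to\infty$ we have, uniformly for $0\leq x\leq1$,
\[
|\{a\in E_q(j):a\leq xq\}|=\big(x\rho_q(j)+o(1)\big)\varphi(q).
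\]
\end{lemma}

\begin{lemma}\label{lem:model}
For all $q$ and all $j\geq\lambda_0$ we have $\rho_q(j)\leq1/\lceil j/2\rceil!$.
\end{lemma}

By Lemma \ref{lem:model}, the series for $C_q(\gamma)$ converges uniformly in $q$ and is $O_\gamma(1)$. Its weights $\rho_q(j)-\rho_q(j+1)$ are non-negative and sum to $1$, so $C_q(\gamma)\geq1/(\gamma+1)$.

\subsection{Proof of Theorem \ref{thm:all}}
Fix an integer $J\geq1$. If $a\in E_q(j)\setminus E_q(j+1)$ then $n(q,a)=a+jq$. Hence
\begin{equation}\label{eq:split}
\sum_{a\in R_q}\Big(\frac{n(q,a)}{q}\Big)^\gamma
=\sum_{j<J}\ \sum_{a\in E_q(j)\setminus E_q(j+1)}\Big(j+\frac aq\Big)^\gamma
+\sum_{a\in E_q(J)}\Big(\frac{n(q,a)}{q}\Big)^\gamma .
\end{equation}
By Lemma \ref{lem:equi} and partial summation, the first sum on the right is
\[
\varphi(q)\sum_{j<J}\big(\rho_q(j)-\rho_q(j+1)\big)\int_j^{j+1}x^\gamma\,\mathrm{d}x+o(\varphi(q)).
\]
Choose $\varepsilon>0$ with $\gamma+2\varepsilon\leq5/2$. By Theorem \ref{thm:tail}, the second sum is at most
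\begin{equation}\label{eq:dyadic}
\sum_{i\geq0}(2^{i+1}J)^\gamma|E_q(2^iJ)|\ll_{\gamma,\varepsilon}\varphi(q)J^{-\varepsilon}.
\end{equation}
Divide \eqref{eq:split} by $\varphi(q)$, let $q\to\infty$, and then let $J\to\infty$. Since the series for $C_q(\gamma)$ converges uniformly, we obtain \eqref{eq:moment}. \qed

\subsection{Proof of Theorem \ref{thm:almost}}
Choose $\varepsilon>0$ with $\gamma+2\varepsilon\leq7$. For $q\in\mathcal{Q}_\varepsilon$, the bound \eqref{eq:dyadic} follows from Theorem \ref{thm:tailalmost}. The rest of the argument is unchanged. \qed

\section{Proof of auxiliary results}\label{sec:aux}

Let $\tau$ be the divisor function. If $(d,q)=1$ and $0\leq x\leq1$, then M\"obius inversion gives, for any integer $c$,
\begin{equation}\label{eq:basic}
|\{a\in R_q:a\leq xq,\ a\equiv c\ (\mathrm{mod}\ d)\}|=\frac{x\varphi(q)}{d}+O(\tau(q)).
\end{equation}
We will also use the following observation repeatedly. If $a\in R_q$ and $p^2\mid a+tq$, then $p\nmid q$, so $t$ is determined modulo $p^2$. In particular, a prime with $p^2>\lambda$ has $p^2\mid a+tq$ for at most one $t$ in the range $0\leq t<\lambda$.

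\subsection{Proof of Lemma \ref{lem:equi}}
By inclusion and exclusion it is enough to count, for each $S\subseteq\{0,\dots,j-1\}$, the $a\in R_q$ with $a\leq xq$ such that $a+tq$ is square-free for all $t\in S$. Fix $z\geq2$. By \eqref{eq:basic}, the number of $a$ for which none of these terms is divisible by $p^2$ with $p\leq z$ is
\[
x\varphi(q)\prod_{p\leq z,\ p\nmid q}\Big(1-\frac{\nu_p(S)}{p^2}\Big)+O_z(\tau(q)).
\]
By \eqref{eq:basic} again, the primes $z<p\leq(jq)^{1/2}$ remove $O_j(\varphi(q)/z+q^{1/2}\tau(q))$ further values of $a$. Extending the product to all $p\nmid q$ changes it by $O_j(1/z)$. The lemma follows on letting $q\to\infty$ and then $z\to\infty$. \qed

\subsection{Proof of Lemma \ref{lem:model}}
Put $m=\lceil j/2\rceil$. A prime $p>j$ covers at most one of $0,\dots,j-1$, and it does so with probability at most $j/p^2$. By \eqref{eq:small}, the event in \eqref{eq:model} requires this to happen for at least $m$ primes $p>j$. Therefore
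\[
\rho_q(j)\leq\frac1{m!}\Big(\sum_{p>j}\frac j{p^2}\Big)^m\leq\frac1{m!},
\]
as required. \qed

\subsection{Small values of $\lambda$}
The estimates of Section \ref{sec:tail} lose small powers of $q$. We therefore need a separate bound when $\lambda$ is small.

\begin{proposition}\label{prop:short}
Let $r\geq1$ be an integer. For $1\leq\lambda\leq q^{1/(4r(r+1))}$ we have
\[
|E_q(\lambda)|\ll_r\varphi(q)\lambda^{-r}.
\]
\end{proposition}

\begin{proof}
We may assume that $\lambda\geq\max(\lambda_0,8r)$. Put $P=q^{1/(2r)}$. The number of $a\in R_q$ such that $p^2\mid a+tq$ for some $p>P$ and some $0\leq t<\lambda$ is at most
\[
\lambda\sum_{P<p\leq(\lambda q)^{1/2}}\Big(\frac q{p^2}+1\Big)\ll\frac{\lambda q}{P}+\lambda^{3/2}q^{1/2}.
\]
For any other $a\in E_q(\lambda)$, it follows from \eqref{eq:small} that there are $\gg_r\lambda^r$ tuples $0\leq t_1<\dots<t_r<\lambda$ such that $p_i^2\mid a+t_iq$ for some primes $p_i\in(\lambda,P]$. These primes are distinct and do not divide $q$. Given the $t_i$ and $p_i$, the number of $a$ is $\varphi(q)(p_1\cdots p_r)^{-2}+O(\tau(q))$ by \eqref{eq:basic}. Summing over the $t_i$ and $p_i$, we find that
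\[
|E_q(\lambda)|\ll_r\varphi(q)\lambda^{-r}+q^{1/2}\tau(q)+\frac{\lambda q}{P}+\lambda^{3/2}q^{1/2}.
\]
Since $\lambda^{r+1}\leq P^{1/2}$ and $\lambda^{r+3/2}\leq q^{5/16}$, the first term dominates.
\end{proof}

\begin{remark}\label{rem:equiv}
If \eqref{eq:conj} holds, then for large $q$ the set $E_q(\lambda)$ is empty beyond the range of Proposition \ref{prop:short}. The argument of Section \ref{sec:main} then gives \eqref{eq:moment} for every $\gamma$. Conversely, \eqref{eq:moment} for every $\gamma$ implies \eqref{eq:conj}, on keeping one term of the sum.
\end{remark}

\section{Proof of the tail estimates}\label{sec:tail}

We first state three propositions and deduce Theorems \ref{thm:tail} and \ref{thm:tailalmost} from them. Their proofs occupy the rest of the section.

Fix a small $\eta$ with $0<\eta\leq1/2000$. Implied constants may depend on $\eta$, except that those in exponents are absolute. Every reduced class contains a square-free number, so we may assume that $q$ is large in terms of $\eta$. Put
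\[
H=q^\eta,\qquad h=\lfloor H/2\rfloor .
\]
Proposition \ref{prop:short} with $r=7$ covers $\lambda\leq q^{1/224}$, and from now on we suppose that
\begin{equation}\label{eq:range}
q^{1/224}\leq\lambda\leq q^{9/20}.
\end{equation}
Note that $\lambda\geq H^8$ and $\lambda/H>q^{1/300}$.

Let $V\geq\lambda^{1/2}$ be a power of two. We write $E_q(\lambda,V)$ for the set of $a\in R_q$ such that at least $\lambda/H$ of the terms $a+tq$, $0\leq t<\lambda$, are divisible by the square of a prime in $(V,2V]$. Each such prime accounts for at most one term. Hence $E_q(\lambda,V)$ is empty unless
\begin{equation}\label{eq:V}
\lambda/H\leq V\leq(\lambda q)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:lattice}
We have
\begin{align}
|E_q(\lambda,V)|&\ll H^4\big(qV^{-2}+q^{2/3}\lambda^{-4/3}\big),\label{eq:pairs}\\
|E_q(\lambda,V)|&\ll H^8\big(V^3\lambda^{-3}+q\lambda^{-5/2}\big).\label{eq:triples}
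\end{align}
\end{proposition}

For $Y\geq q^{1/300}$, let
\[
E_q^*(\lambda,Y)=E_q(\lambda)\setminus\bigcup_{V\leq Y}E_q(\lambda,V).
\]
Let $B_q(Y)$ be the set of $b\in R_q$ such that at least $h/4$ of the terms $b+jq$, $0\leq j<h$, are divisible by the square of a prime greater than $Y$. The next proposition is the division step described in Section \ref{sec:motivation}.

\begin{proposition}\label{prop:divide}
We have
\[
|E_q^*(\lambda,Y)|\ll|B_q(Y)|\qquad\text{and}\qquad
\min\Big(|E_q^*(\lambda,Y)|,\frac\lambda H\Big)\ll\frac{H^2}{\lambda}|B_q(Y)|.
\]
\end{proposition}

\begin{proposition}\label{prop:B}
We have
\begin{equation}\label{eq:Bone}
|B_q(Y)|\ll H^4q^2Y^{-4},
\end{equation}
and, for large $Q$,
\begin{equation}\label{eq:Bav}
\sum_{Q<q\leq2Q}|B_q(q^{1/300})|\ll Q^{8/7+O(\eta)}.
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:tail}}
We will show that, in the range \eqref{eq:range},
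\begin{equation}\label{eq:goal}
|E_q(\lambda)|\ll H^{10}q\lambda^{-5/2}.
\end{equation}
In this range $H^{10}q\ll\varphi(q)\lambda^\varepsilon$ if $\eta$ is small in terms of $\varepsilon$. Moreover \eqref{eq:goal} shows that $E_q(\lambda)$ is empty for $\lambda=\lfloor q^{9/20}\rfloor$, and hence for all larger $\lambda$. So \eqref{eq:goal} implies the theorem.

Suppose first that $\lambda\leq q^{2/7}H^3$. By \eqref{eq:small} and the pigeonhole principle, each $a\in E_q(\lambda)$ lies in one of the $O(\log q)$ sets $E_q(\lambda,V)$. If $V\geq\lambda^{5/4}$ we use \eqref{eq:pairs}, where
\[
qV^{-2}\leq q\lambda^{-5/2},\qquad
q^{2/3}\lambda^{-4/3}=q\lambda^{-5/2}\big(\lambda q^{-2/7}\big)^{7/6}\leq H^{7/2}q\lambda^{-5/2}.
\]
If $V<\lambda^{5/4}$ we use \eqref{eq:triples}. Here $V^3\lambda^{-3}\leq\lambda^{3/4}\leq q\lambda^{-5/2}$, because $\lambda\leq q^{4/13}$. Summing over $V$ gives \eqref{eq:goal}.

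Now suppose that $\lambda>q^{2/7}H^3$, and take
\[
Y=q^{1/4}\lambda^{3/8}.
\]
If $V\leq Y$ and $E_q(\lambda,V)$ is non-empty, then $\lambda^{5/8}\leq Hq^{1/4}$ by \eqref{eq:V}. It follows that
\[
V^3\lambda^{-3}\leq q^{3/4}\lambda^{-15/8}\leq Hq\lambda^{-5/2}.
\]
By \eqref{eq:triples}, the sets $E_q(\lambda,V)$ with $V\leq Y$ together contain $O(H^{10}q\lambda^{-5/2})$ elements. For the remaining classes, Proposition \ref{prop:divide} and \eqref{eq:Bone} give
\[
\min\Big(|E_q^*(\lambda,Y)|,\frac\lambda H\Big)\ll H^6q\lambda^{-5/2}.
\]
The right side is at most $\lambda H^{-9/2}$, which is $o(\lambda/H)$. So the minimum is $|E_q^*(\lambda,Y)|$, and \eqref{eq:goal} follows. \qed

\subsection{Proof of Theorem \ref{thm:tailalmost}}
By Proposition \ref{prop:short} and Theorem \ref{thm:tail}, only the range \eqref{eq:range} needs attention. Take $Y=q^{1/300}$. Since $Y<\lambda/H$, we have $E_q^*(\lambda,Y)=E_q(\lambda)$ by \eqref{eq:V}.

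By \eqref{eq:Bav}, there is an absolute constant $c$ such that
\[
|B_q(Y)|\leq q^{1/7+c\eta}
\]
for all but $O(Q^{1-\eta})$ of the $q\leq Q$. Consider such a $q$, and suppose that $\eta$ is small enough. If $\lambda\leq q^{1/10}$, the first bound of Proposition \ref{prop:divide} gives
\[
|E_q(\lambda)|\ll q^{1/7+c\eta}\leq q\lambda^{-7}.
\]
If $\lambda>q^{1/10}$, the right side of the second bound is $o(\lambda/H)$, and so
\[
|E_q(\lambda)|\ll q^{1/7+(c+2)\eta}\lambda^{-1}.
\]
Thus $E_q(\lambda)$ is empty unless $\lambda\ll q^{1/7+(c+2)\eta}$, and in that case $|E_q(\lambda)|\ll q^{1+7(c+2)\eta}\lambda^{-7}$. The theorem follows on choosing $\eta$ small in terms of $\varepsilon$. \qed

\subsection{Proof of Proposition \ref{prop:lattice}}
We call an integer vector \emph{primitive} if its entries have no common factor. The following facts are standard, compare \cite{HB84}.

\begin{lemma}\label{lem:geom}
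Let $Z\geq1$ and $A>0$.
\begin{enumerate}
\item[(i)] Suppose that $N$ vectors in $[1,Z]^2$ or $[1,Z]^3$ lie in a plane through the origin, and that any two of them span a parallelogram of area at least $A$. Then $N\leq1+O(Z^2/A)$. In particular, a sublattice of $\mathbb{Z}^2$ of index $A$ contains $O(1+Z^2/A)$ primitive vectors in $[1,Z]^2$.
\item[(ii)] If a lattice in $\mathbb{R}^3$ of determinant $A$ has three linearly independent vectors in $[1,Z]^3$, then it has $O(Z^3/A)$ points in $[1,Z]^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the vectors lie in a sector of angle at most $\pi/2$ and radius $O(Z)$. Order them by angle. Consecutive vectors form $N-1$ triangles with the origin. These have disjoint interiors, and each has area at least $A/2$. For the last assertion of (i), note that distinct primitive vectors with positive entries are not proportional.

In (ii), the parallelepiped spanned by the three vectors contains a fundamental domain for the lattice. The translates of this domain by the points being counted are disjoint, and they lie in a ball of radius $O(Z)$.
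\end{proof}

We may assume \eqref{eq:V}. Put $W=\lambda q/V^2\geq1$. Each $a\in E_q(\lambda,V)$ has at least $\lambda/H$ terms of the form
\begin{equation}\label{eq:terms}
a+tq=wp^2,\qquad 0\leq t<\lambda,\quad V<p\leq2V,\quad 1\leq w\leq W.
\end{equation}
We fix one representation for each such term. Then $(wp,q)=1$, and different terms have different primes.

Any common divisor of $a+tq$ and $a+t'q$ divides $t-t'$. So, given $t$, the number of $t'\neq t$ with $(a+tq,a+t'q)>H^2$ is at most
\[
\sum_{d\mid a+tq,\ d>H^2}\frac{2\lambda}{d}\leq\frac{2\lambda\,\tau(a+tq)}{H^2}=o(\lambda/H).
\]
For $r=2,3$, let $N_r$ be the number of tuples $(w_1,\dots,w_r,p_1,\dots,p_r)$ such that
\begin{equation}\label{eq:cong}
w_1p_1^2\equiv\dots\equiv w_rp_r^2\pmod q,\qquad (w_1,w_2)\leq H^2,
\end{equation}
where $1\leq w_i\leq W$, the $p_i$ are distinct primes in $(V,2V]$, and $(w_ip_i,q)=1$. We have just shown that each $a\in E_q(\lambda,V)$ gives $\gg(\lambda/H)^r$ such tuples. A tuple determines $a$, so
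\begin{equation}\label{eq:Nr}
|E_q(\lambda,V)|\ll(H/\lambda)^rN_r\qquad(r=2,3).
\end{equation}
The greatest common divisor of $w_1,\dots,w_r$ is at most $H^2$ and is coprime to $q$. Dividing by it preserves \eqref{eq:cong}. So we may restrict to primitive $\mathbf{w}=(w_1,\dots,w_r)$ at the cost of a factor $H^2$.

\smallskip
\noindent\emph{Pairs.} For fixed $p_1,p_2$, the vector $\mathbf{w}$ lies in a lattice of index $q$. Lemma \ref{lem:geom}(i) gives
\[
N_2\ll H^2V^2(1+W^2/q).
\]
Alternatively, fix $w_1,w_2$. Then $p_1\equiv\xi p_2\pmod q$, where $\xi$ is one of the $O(\tau(q))$ square roots of the unit $w_2\overline{w}_1$. The vector $(p_1,p_2)$ is primitive, so
\[
N_2\ll HW^2(1+V^2/q).
\]
Now $\min(V^2,W^2)\leq(V^2W)^{2/3}=(\lambda q)^{2/3}$ and $V^2W^2/q=\lambda^2qV^{-2}$. Hence \eqref{eq:pairs} follows from \eqref{eq:Nr}.

\smallskip
\noindent\emph{Triples.} Fix $\mathbf{p}=(p_1,p_2,p_3)$, and put $\mathbf{y}=(\overline{p}_1^{\,2},\overline{p}_2^{\,2},\overline{p}_3^{\,2})$. The congruences in \eqref{eq:cong} say that $\mathbf{w}$ lies in the lattice $\mathbb{Z}\mathbf{y}+q\mathbb{Z}^3$, of determinant $q^2$. Let $\mathcal{W}(\mathbf{p})$ be the set of primitive vectors of this lattice in $[1,W]^3$ whose entries are coprime to $q$. If $\mathcal{W}(\mathbf{p})$ lies on a line through the origin, it has at most one element. If it spans $\mathbb{R}^3$, it has $O(W^3/q^2)$ elements by Lemma \ref{lem:geom}(ii).

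Suppose that $\mathcal{W}(\mathbf{p})$ spans a plane, with primitive normal vector $\mathbf{c}=\mathbf{c}(\mathbf{p})$. The cross product of two distinct elements is a non-zero integer multiple of $\mathbf{c}$. It also vanishes modulo $q$, since both elements are multiples of $\mathbf{y}$ modulo $q$. Its length is therefore at least $q|\mathbf{c}|$. As $|\mathcal{W}(\mathbf{p})|\geq2$, Lemma \ref{lem:geom}(i) gives
\begin{equation}\label{eq:plane}
|\mathcal{W}(\mathbf{p})|\ll\frac{W^2}{q|\mathbf{c}|}.
\end{equation}
Each element of $\mathcal{W}(\mathbf{p})$ is in fact a unit multiple of $\mathbf{y}$ modulo $q$, and so
\begin{equation}\label{eq:dual}
c_1\overline{p}_1^{\,2}+c_2\overline{p}_2^{\,2}+c_3\overline{p}_3^{\,2}\equiv0\pmod q.
\end{equation}

Let $C_0=\frac1{10}\min(V^{1/2},qV^{-2})$. We claim that, for $1\leq C\leq C_0$, there are $O(C^2V^2)$ such triples $\mathbf{p}$ with $|\mathbf{c}(\mathbf{p})|\leq C$. By symmetry we may suppose that $c_3\neq0$. Fix $c_1,c_2,p_1,p_2$. If both $(c_3,p_3)$ and $(c_3',p_3')$ satisfy \eqref{eq:dual}, then $q$ divides $c_3(p_3')^2-c_3'p_3^2$. This integer has absolute value at most $8CV^2<q$, so it is zero. Since $0<|c_3|<p_3$, we must have $p_3=p_3'$, which proves the claim.

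Summing dyadically over $|\mathbf{c}|\leq C_0$, and trivially over the other triples, we get
\[
\sum_{\mathbf{p}}\frac1{|\mathbf{c}(\mathbf{p})|}\ll C_0V^2+\frac{V^3}{C_0}\ll V^{5/2}+\frac{V^5}{q},
\]
where $\mathbf{p}$ runs over the triples for which $\mathcal{W}(\mathbf{p})$ spans a plane. Together with \eqref{eq:plane} and the other two cases, this gives
\begin{align*}
N_3&\ll H^2\Big(V^3+\frac{V^3W^3}{q^2}+\frac{W^2}{q}\Big(V^{5/2}+\frac{V^5}{q}\Big)\Big)\\
&=H^2\lambda^3\Big(\frac{V^3}{\lambda^3}+\frac q{V^3}+\frac{q}{\lambda V^{3/2}}+\frac V\lambda\Big).
\end{align*}
Since $V\geq\lambda/H$, the last bracket is $O(H^3(V^3\lambda^{-3}+q\lambda^{-5/2}))$. Now \eqref{eq:triples} follows from \eqref{eq:Nr}. \qed

\subsection{Proof of Proposition \ref{prop:divide}}
Write $E^*=E_q^*(\lambda,Y)$, $K=\lambda/H$ and $z=H^{1/2}$. Let $\mathcal{K}$ be the set of primes in $(K,2K]$ that do not divide $q$. As $K>q^{1/300}$, a positive integer up to $q^2$ has $O(1)$ prime factors greater than $K$. In particular
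\[
K/\log q\ll|\mathcal{K}|\leq K.
\]

Fix $a\in E^*$. Let $\mathcal{T}$ be the set of terms $a+tq$, $0\leq t<\lambda$, that are divisible by $p^2$ for some prime $z<p\leq Y$. The primes $p\leq2\lambda^{1/2}$ contribute $O(\lambda/z+\lambda^{1/2})$ terms. The other primes lie in $O(\log q)$ ranges $(V,2V]$ with $\lambda^{1/2}\leq V\leq Y$. Each range contributes fewer than $\lambda/H$ terms, by the definition of $E^*$. Hence
\begin{equation}\label{eq:T}
|\mathcal{T}|\ll\lambda H^{-1/2}.
\end{equation}

For $k\in\mathcal{K}$, define $b=b(a,k)\in R_q$ by $kb\equiv a\pmod q$. The numbers
\begin{equation}\label{eq:multiples}
k(b+jq),\qquad 0\leq j<h,
\end{equation}
are congruent to $a$ and are at most $2Khq\leq\lambda q$. So none of them is square-free. Call the pair $(a,k)$ \emph{good} if at most $h/10$ of them lie in $\mathcal{T}$. Each element of $\mathcal{T}$ has $O(1)$ divisors in $\mathcal{K}$. By \eqref{eq:T}, the number of $k$ for which $(a,k)$ is not good is therefore
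\[
\ll|\mathcal{T}|/h\ll KH^{-1/2}=o(|\mathcal{K}|).
\]
Thus each $a\in E^*$ forms a good pair with at least half of the $k\in\mathcal{K}$.

We claim that $b(a,k)\in B_q(Y)$ for every good pair. Discard the $j$ for which the number \eqref{eq:multiples} lies in $\mathcal{T}$. There are at most $h/10$ of these. Next discard the $j$ for which $p^2\mid b+jq$ with some $p\leq z$. There are at most $0.46h+z$ of these. Finally discard the $j$ with $k\mid b+jq$, of which there is at most one because $k>h$. Since $z=o(h)$, at least $h/4$ values of $j$ remain. For each of them $b+jq$ is not square-free, and any prime whose square divides it exceeds $Y$. This proves the claim.

Some $k\in\mathcal{K}$ forms a good pair with at least half of the $a\in E^*$. For this $k$ the map $a\mapsto b(a,k)$ is injective, so $|E^*|\leq2|B_q(Y)|$. This is the first bound.

For the second, assume that $E^*$ is non-empty and choose $\mathcal{A}\subseteq E^*$ of size $\min(|E^*|,\lfloor K\rfloor)$. We count the solutions of
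\begin{equation}\label{eq:collision}
ak'\equiv a'k\pmod q,\qquad a,a'\in\mathcal{A},\quad k,k'\in\mathcal{K}.
\end{equation}
Note that $4K^2<q$. If $a=a'$, then $k=k'$. If $a\neq a'$, then $k\neq k'$. In that case two solutions $(k_1,k_1')$ and $(k_2,k_2')$ with the same $a,a'$ satisfy $k_1k_2'\equiv k_2k_1'\pmod q$. This congruence is an equality, so the two solutions coincide by unique factorisation. Hence \eqref{eq:collision} has at most
\[
|\mathcal{A}||\mathcal{K}|+|\mathcal{A}|^2\leq2|\mathcal{A}|K
\]
solutions. Now \eqref{eq:collision} says exactly that $b(a,k)=b(a',k')$. Applying the Cauchy--Schwarz inequality to the good pairs in $\mathcal{A}\times\mathcal{K}$, we obtain
\[
\Big(\frac{|\mathcal{A}||\mathcal{K}|}{2}\Big)^2\leq2|\mathcal{A}|K\,|B_q(Y)|.
\]
Therefore $|\mathcal{A}|\ll K^{-1}(\log q)^2|B_q(Y)|\ll H^2\lambda^{-1}|B_q(Y)|$, as required. \qed

\subsection{Proof of Proposition \ref{prop:B}}
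Let $b\in B_q(Y)$. Two of the terms $b+jq$, $0\leq j<h$, have the form $u_1p_1^2$ and $u_2p_2^2$, with
\[
Y<p_1,p_2\leq(qH)^{1/2},\qquad 1\leq u_1,u_2\leq qHY^{-2}.
\]
The primes are distinct because $Y^2>h$. There are at most $q^2H^2Y^{-4}$ choices of $u_1,u_2$. For each choice, the congruence $u_1p_1^2\equiv u_2p_2^2\pmod q$ places the primitive vector $(p_1,p_2)$ in one of $O(\tau(q))$ lattices of index $q$. By Lemma \ref{lem:geom}(i), each lattice contains $O(H)$ such vectors. As $u_1p_1^2$ determines $b$, we obtain \eqref{eq:Bone}.

For \eqref{eq:Bav}, let $Q<q\leq2Q$ and $b\in B_q(q^{1/300})$. By the pigeonhole principle there is a power of two $V=Q^v$, with $1/350\leq v\leq1$, such that at least $400$ of the terms $b+jq$, $0\leq j<h$, are divisible by the square of a prime in $(V,2V]$. Since $V^2>h$, different terms give different primes. There are $O(\log Q)$ values of $V$. So it suffices to show that the number $T(V)$ of such pairs $(b,q)$ with a given $V$ is $O(Q^{8/7+O(\eta)})$.

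Let $1\leq r\leq400$. Fix indices $0\leq j_1<\dots<j_r<(2Q)^\eta$ and distinct primes $p_1,\dots,p_r$ in $(V,2V]$. The conditions $p_i^2\mid b+j_iq$ place the primitive vector $(b,q)\in[1,2Q]^2$ in a lattice of index $(p_1\cdots p_r)^2$. Lemma \ref{lem:geom}(i) gives
\[
T(V)\ll Q^{r\eta}V^r\Big(1+\frac{Q^2}{V^{2r}}\Big)=Q^{r\eta}\big(Q^{rv}+Q^{2-rv}\big).
\]
This is sufficient if $6/7\leq rv\leq8/7$. When $v\leq2/7$ there is such an $r$, because the interval $[6/7,8/7]$ has length $2/7$, and then $r\leq400$ because $v\geq1/350$. When $2/7\leq v\leq8/21$ we take $r=3$.

Finally let $v>8/21$. Take three of the terms, say $b+j_iq=u_ip_i^2$ with $j_1<j_2<j_3$. Then $u_i\ll Q^{1+\eta}V^{-2}$ and
\[
(j_3-j_2)u_1p_1^2+(j_2-j_1)u_3p_3^2=(j_3-j_1)u_2p_2^2 .
\]
Fix the $j_i$, the $u_i$ and $p_2$. We are left with an equation $Ap_1^2+Bp_3^2=n$, where $A,B,n$ are positive integers of size $Q^{O(1)}$. A solution gives an algebraic integer $Ap_1+p_3\sqrt{-AB}$ of norm $An$ in an imaginary quadratic field. So there are at most $6\tau(An)\ll Q^\eta$ solutions, and each one determines $b$ and $q$. Therefore
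\[
T(V)\ll Q^{O(\eta)}(QV^{-2})^3V=Q^{3-5v+O(\eta)}.
\]
Since $3-5v<23/21<8/7$, this completes the proof. \qed

\end{document}
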